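# The theorems of Khintchine, Schmidt and Gallagher for products of self-similar measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weighted Khintchine–Schmidt theorem for products of self-similar measures and arbitrary non-increasing approximation functions, with an essentially square-root error term. This removes the balance and proportionality hypotheses of Aggarwal–Gorodnik and of Zhang. We also prove Gallagher's multiplicative theorem for these measures, and its divergence half for every self-similar measure on $\mathbb R^d$.

## 1. Introduction

A *self-similar measure* on $\mathbb R^d$ is a probability measure $\sigma=\sum_e p_e(\phi_e)_*\sigma$, where $p_e>0$ and $(\phi_e)$ is a finite family of contracting similarities with no common invariant proper affine subspace.

A *self-similar product* is a measure $\nu=\nu_1\otimes\dots\otimes\nu_d$, $d\ge1$, in which each $\nu_i$ is a self-similar measure on $\mathbb R$ defined by increasing maps. The contraction ratios are arbitrary and no separation condition is imposed. Lebesgue measure $\lambda$ on $[0,1]^d$ is an example of both notions.

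We write $|A|$ for the Lebesgue measure of a set $A$, and $\langle x\rangle$ for the distance from $x$ to $\mathbb Z$.

### Known results

For Lebesgue measure, Schmidt [S] counted the solutions of $|q\theta_i+p_i|\le\psi_i(q)$, $1\le i\le d$, for arbitrary non-increasing $\psi_i$. Gallagher [G] proved the zero–one law for $\prod_i\langle q\theta_i\rangle<\psi(q)$. For fractal measures, the best results I know are the following.

* After Khalil–Luethi [KL], Bénard, He and Zhang [BHZ1, BHZ2] proved Khintchine's dichotomy and Schmidt's asymptotic for all self-similar measures when $\psi_1=\dots=\psi_d$. Shao [Sh] extended the dichotomy to non-degenerate $C^{1+\alpha}$ images of these measures.
* Aggarwal and Gorodnik [AG] allowed distinct $\psi_i$, for self-similar products in which all maps have the same ratio. They assume *balance*: $\psi_i\le(\psi_1\cdots\psi_d)^\alpha$ for some $\alpha>0$. In the divergent case they also assume *proportionality*: the increments of the functions $\log\psi_i$ are comparable.
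* Zhang [Z] extended [AG] to all self-similar products, keeping both hypotheses on the $\psi_i$. The asymptotics in [BHZ2, AG, Z] have no error term.
* In the multiplicative problem, Kleinbock, Lindenstrauss and Weiss [KLW] treated $\psi(q)=q^{-1-\varepsilon}$ for friendly measures. Chow and Yu [CY] proved Gallagher's theorem for product measures of large Fourier $\ell^1$-dimension, and its divergence half without the product assumption. Their conditions exclude powers of the middle-third Cantor measure. They conjectured that Gallagher's theorem holds for every missing-digit measure not supported on a hyperplane.

### New results

Call $A\subset\mathbb R^n$ *solid* if $y\in A$ and $|y_i'|\le|y_i|$ for all $i$ imply $y'\in A$. This is the symmetric form of the property used in [G]. Given solid Borel sets $[-1,1]^d\supset A_1\supset A_2\supset\cdots$, put
$$\mathcal N(\theta,T)=\#\{(p,q)\in\mathbb Z^d\times\mathbb N: q\le T,\ q\theta+p\in A_q\},\qquad S(T)=\sum_{q\le T}|A_q|.$$

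**Theorem 1.** *Let $\nu$ be a self-similar product. There is $\eta_0=\eta_0(\nu)>0$ such that the following holds for every such sequence $(A_q)$ and $\nu$-almost every $\theta$. If $S$ is bounded, so is $\mathcal N(\theta,\cdot)$. Otherwise, for every $\varepsilon>0$, as $T\to\infty$,*
$$\mathcal N(\theta,T)-S(T)\ll\begin{cases}S(T)^{d/(d+1)+\varepsilon}&\text{always},\\ S(T)^{1/2+\varepsilon}&\text{if every }A_q\text{ is a product of intervals},\\ S(T)^{1/2}(\log S(T))^{2+\varepsilon}&\text{if }|A_q|\ll q^{-1+\eta_0}.\end{cases}$$

**Corollary 2.** *Let $\nu$ be a self-similar product and let $\psi_1,\dots,\psi_d:\mathbb N\to[0,1]$ be any non-increasing functions. Put $S(T)=2^d\sum_{q\le T}\psi_1(q)\cdots\psi_d(q)$. For $\nu$-almost every $\theta$ and every $\varepsilon>0$, the number of solutions of $|q\theta_i+p_i|\le\psi_i(q)$ $(1\le i\le d)$ with $1\le q\le T$ is*
$$S(T)+O\big(1+S(T)^{1/2+\varepsilon}\big).$$

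This contains the counting theorems of [AG] and [Z]. It also covers unbalanced systems, such as $\psi_1(q)=1/q$, $\psi_2(q)=1/\log(q+2)$.

**Corollary 3.** *Let $\nu$ be a self-similar product and let $\psi\ge0$ be non-increasing. The set of $\theta$ with $\prod_i\langle q\theta_i\rangle<\psi(q)$ for infinitely many $q$ is $\nu$-null if $\sum_q\psi(q)(\log q)^{d-1}$ converges, and has full $\nu$-measure otherwise.*

The divergence half needs no product structure.

**Theorem 4.** *Let $\sigma$ be any self-similar measure on $\mathbb R^d$. Let $\psi\ge0$ be non-increasing with $\sum_q\psi(q)(\log q)^{d-1}=\infty$. Then $\sigma$-almost every $\theta$ satisfies $\prod_i\langle q\theta_i\rangle<\psi(q)$ for infinitely many $q$.*

Thus the Chow–Yu conjecture holds for all product measures, and its divergence half holds in general. The convergence half for non-product measures is not treated here.

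We now state the dynamical result behind Theorem 1. Let $X$ be the space of unimodular lattices in $\mathbb R^{d+1}$, with coordinates $(z_1,\dots,z_d,z_0)$. For vectors, $|\cdot|$ is the $\ell^1$ norm. For $t,\theta\in\mathbb R^d$ put
$$a_t=\operatorname{diag}(e^{t_1},\dots,e^{t_d},e^{-t_1-\dots-t_d}),\qquad u(\theta)=\begin{pmatrix}1_d&\theta\\0&1\end{pmatrix},\qquad \Lambda_t(\theta)=a_tu(\theta)\mathbb Z^{d+1}.$$
For a function $F$, let $\|F\|$ be its supremum norm plus its Lipschitz constant.

**Theorem 5.** *For every self-similar product $\nu$ there is $c>0$ such that, for all $t\in[0,\infty)^d$ and all bounded Lipschitz functions $\varphi$ on $\mathbb R^d$ and $F$ on $X$,*
$$\int\varphi(\theta)F(\Lambda_t(\theta))\,d\nu(\theta)=\nu(\varphi)\int F(\Lambda_t(\theta))\,d\lambda(\theta)+O\big(e^{-c|t|}\|\varphi\|\|F\|\big).\tag{$*$}$$

The error term in [Z] is $e^{-c\min t_i}$, which gives nothing near the walls $t_i=0$. Convergence to Haar measure fails there, because $\Lambda_t(\theta)$ always contains a vector of length $e^{t_i}$. Theorem 5 says that $\nu$ nevertheless behaves like $\lambda$, with an error exponentially small in $\max t_i$.

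The second new ingredient is Lemma 10. It transfers almost-everywhere statements from $\lambda$ to $\nu$ using only $(*)$, so no correlation estimate at comparable times is needed. It is related in spirit to the moment transference of [CY], but it compares the laws of whole sequences.

## 2. The equidistribution results we use

Give $\mathrm{SL}_{d+1}(\mathbb R)$ the right-invariant Riemannian metric defined by the Hilbert–Schmidt norm, and give $X$ the quotient metric. Let $m_X$ be the Haar probability measure and $\operatorname{inj}$ the injectivity radius.

A matrix $h$ of determinant $\pm1$ acts on $X$. It preserves $m_X$, and its Lipschitz constant is at most the operator norm of $\operatorname{Ad}h$. In particular
$$\|F\circ a_t\|\le e^{2|t|}\|F\|,\qquad \theta\mapsto\Lambda_t(\theta)\text{ is }e^{2|t|}\text{-Lipschitz}.\tag{1}$$

We quote two theorems, both at present arXiv preprints. They assert that there are $c>0$ and $l\in\mathbb N$, depending on $\nu$, such that
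$$\Big|\int F(a_tu(\theta)x)\,d\nu(\theta)-m_X(F)\Big|\ll_\nu \operatorname{inj}(x)^{-1}e^{-c\min_it_i}\|F\|_{C^l}\tag{2}$$
for all $x\in X$ and all smooth $F$ with finite $C^l$-norm, in each of the following cases.

* **(A)** $\nu$ is a self-similar measure on $\mathbb R^d$, $d\ge1$, and $t_1=\dots=t_d>0$ [BHZ2, Theorem 1.2].
* **(B)** $\nu$ is a self-similar product and $t\in(0,\infty)^d$ [Z, Theorem 1.3]. For $d=1$ this is contained in (A).

Mollifying $F$ at scale $s$ changes it by $O(s\|F\|)$ and gives $C^l$-norm $O(s^{-l}\|F\|)$. So, after decreasing $c$, we may replace $\|F\|_{C^l}$ by $\|F\|$ in (2).

Let $0<r\le1$. Iterate the self-similarity relation along each word until its contraction ratio is first at most $r$. In case (B), do this separately in each coordinate. This writes $\nu$ as a convex combination of images of $\nu$ under maps $\theta\mapsto b+M\theta$ with $b=O(1)$. In case (A), $M$ is a linear similarity of ratio $\asymp r$. In case (B), $M$ is diagonal with entries $\asymp r$. We call these images the *$r$-pieces* of $\nu$.

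**Lemma 6.** *In cases (A) and (B), every $r$-piece $\nu'$ satisfies*
$$\int F(\Lambda_t(\theta))\,d\nu'(\theta)=m_X(F)+O\big(r^{-2}e^{-c\min t_i}\|F\|\big).$$

*Proof.* The matrix $h=|\det M|^{-1/(d+1)}\operatorname{diag}(M,1)$ commutes with $a_t$, and
$$\Lambda_t(b+M\theta)=h\,a_tu(\theta)x,\qquad x=h^{-1}u(b)\mathbb Z^{d+1}.$$
Since $\operatorname{Ad}h^{\pm1}$ has norm $O(1/r)$, we have $\|F\circ h\|\ll\|F\|/r$ and $\operatorname{inj}(x)\gg r$. Apply (2) to $F\circ h$. ∎

## 3. Equidistribution up to the walls

**Lemma 7.** *Let $\sigma$ be a self-similar measure on $\mathbb R$. There is $\delta\in(0,1]$ such that, for all $L\ge H\ge1$, some $O(H)$-Lipschitz function $\Phi:\mathbb R\to[0,1]$ satisfies*
$$|\hat\sigma(Lx)|\le\Phi(x)\quad(x\in\mathbb R),\qquad\int_{-R}^R\Phi\ll RH^{-\delta}\quad(R\ge1).$$

*Proof.* For some $\delta\in(0,1]$ we have $\sigma([x-s,x+s])\ll s^{2\delta}$ for all $x$ and all $s>0$; see [FL, Proposition 2.2] or [BHZ1, Lemma 2.1]. Majorising $1_{[-U,U]}$ by a multiple of a Fejér kernel gives
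$$\int_{-U}^U|\hat\sigma|^2\ll U\,(\sigma\otimes\sigma)\{|y-y'|\le1/U\}\ll U^{1-2\delta}.$$
Hence $\int_{-U}^U|\hat\sigma|\ll U^{1-\delta}$.

Decompose $\sigma$ into $(H/L)$-pieces, with weights $p_\omega$ and ratios $r_\omega$. Since $Lr_\omega\asymp H$, the function $\Phi(x)=\sum_\omega p_\omega|\hat\sigma(Lr_\omega x)|$ has the required properties. ∎

On a wall, $\Lambda_t(\theta)$ lies in a torus bundle over a smaller space of lattices. We use Fourier series on the fibres, as is usual for affine lattices (see [St]). Lemma 7 bounds the Fourier coefficients by a slowly varying function, which equidistribution in the base can control.

**Proposition 8.** *For each non-empty $I\subset\{1,\dots,d\}$ there is a probability measure $\mu_I$ on $X$ with the following property. For every self-similar product $\nu$ there is $c>0$ such that, whenever $t_j=0$ for $j\notin I$ and $m:=\min_{i\in I}t_i>0$,*
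$$\int\varphi(\theta)F(\Lambda_t(\theta))\,d\nu(\theta)=\nu(\varphi)\mu_I(F)+O\big(e^{-cm}\|\varphi\|\|F\|\big).$$

*Proof.* We may assume that $m$ is large. Let $J$ be the complement of $I$. Write $\mathbb R^{d+1}=W\oplus\mathbb R^J$ with $W=\mathbb R^{I\cup\{0\}}$. Let $X_I$ be the space of unimodular lattices in $W$, and let $\Delta_t(\theta_I)\in X_I$ be the analogue of $\Lambda_t(\theta)$.

Put $r=e^{-c_1m}$ with $c_1\le1/2$ small, and let $\nu'=\nu_I'\otimes\nu'_J$ be an $r$-piece of $\nu$. By Lemma 6 in dimension $\#I$, there is $c_2\in(0,1]$ such that
$$\int G(\Delta_t(\theta_I))\,d\nu_I'=m_{X_I}(G)+O(e^{-c_2m}\|G\|)\tag{3}$$
for all bounded Lipschitz $G$ on $X_I$.

The function $\varphi$ varies by $O(r\|\varphi\|)$ on the support of $\nu'$. So it suffices to prove, uniformly in $\nu'$, that
$$\int F(\Lambda_t(\theta))\,d\nu'=\mu_I(F)+O(e^{-cm}\|F\|).$$
If $J=\emptyset$, this is (3) with $\mu_I=m_X$. Assume from now on that $J\ne\emptyset$, so $2\le\dim W\le d$.

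*Step 1: the bundle.* For $\Delta\in X_I$ and $\xi\in V:=\operatorname{Hom}(W,\mathbb R^J)$ put
$$[\Delta,\xi]=\{w+\xi w+p:\ w\in\Delta,\ p\in\mathbb Z^J\}\in X.$$
Then $\Lambda_t(\theta)=[\Delta_t(\theta_I),\xi_\theta]$, where $\xi_\theta w=e^{|t|}w_0\,\theta_J$.

The function $F_\Delta(\xi)=F([\Delta,\xi])$ is periodic under the lattice $\operatorname{Hom}(\Delta,\mathbb Z^J)\subset V$. It is $O(\|F\|)$-Lipschitz uniformly in $\Delta$, because adding $\xi'$ to $\xi$ amounts to applying the unipotent map $w+y\mapsto w+\xi'w+y$.

Let $\bar F(\Delta)$ be the mean of $F_\Delta$, and define $\mu_I(F)=m_{X_I}(\bar F)$. For $g\in\mathrm{SL}(W)$ we have $(g\oplus1)[\Delta,\xi]=[g\Delta,\xi g^{-1}]$. Hence $\|\bar F\|\ll\|F\|$.

*Step 2: Fourier expansion.* The characters of $V/\operatorname{Hom}(\Delta,\mathbb Z^J)$ are
$$\xi\mapsto\exp\Big(2\pi i\sum_{j\in J}(\xi w^j)_j\Big),\qquad (w^j)_{j\in J}\in\Delta^J.$$
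Fix a Schwartz function on $V$ of integral $1$ whose Fourier transform is supported in the unit ball of $W^J$. For $R\ge1$, convolve $F_\Delta$ with the rescaling of this function to scale $1/R$. This changes $F_\Delta$ by $O(\|F\|/R)$. The result is a trigonometric polynomial with coefficients $O(\|F\|)$ and constant term $\bar F(\Delta)$. Therefore
$$\Big|\int F_\Delta(\xi_\theta)\,d\nu_J'-\bar F(\Delta)\Big|\ll\|F\|\Big(\frac1R+\sum_{\substack{0\ne(w^j)\in\Delta^J\\|w^j|\le R}}\ \prod_{j\in J}\big|\widehat{\nu_j'}(e^{|t|}w^j_0)\big|\Big).\tag{4}$$

We have $|\widehat{\nu'_j}(e^{|t|}x)|=|\hat\nu_j(L_jx)|$ with $L_j\asymp re^{|t|}\ge e^{m/2}$. Apply Lemma 7 to each $\nu_j$, $j\in J$, with $H=e^{c_2m/4}$ and a common $\delta$. Let $\Phi$ be the sum of the resulting functions, and take $R=H^{\delta/(8d^2)}$.

*Step 3: exceptional base points.* For $w\in W$ and $\Delta\in X_I$ define
$$f(w)=\min\big\{1,\ (2-R|w|)_++H^{\delta/2}\Phi(w_0)(2-|w|/R)_+\big\},\qquad G(\Delta)=\max_{0\ne w\in\Delta}f(w).$$
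The function $f$ is supported in $\{|w|\le2R\}$ and is $O(H^2)$-Lipschitz. Hence $\|G\|\ll RH^2\le H^3$. Siegel's mean value theorem gives
$$m_{X_I}(G)\le\int_Wf\ll R^{-2}+R^{d}H^{-\delta/2}\ll R^{-1}.$$
By (3), the set of $\theta_I$ with $G(\Delta_t(\theta_I))=1$ has $\nu'_I$-measure $O(R^{-1}+H^{-1})=O(R^{-1})$.

Suppose that $G(\Delta)<1$. Then all non-zero vectors of $\Delta$ are longer than $1/R$, so $\Delta$ has $O(R^{2d})$ vectors with $|w|\le R$. Each non-zero one satisfies $\Phi(w_0)<H^{-\delta/2}$. The sum in (4) is therefore $O(R^{2d^2}H^{-\delta/2})=O(R^{-1})$.

Integrating (4) over $\theta_I$, and using the trivial bound on the exceptional set, we get
$$\int F(\Lambda_t(\theta))\,d\nu'=\int\bar F(\Delta_t(\theta_I))\,d\nu_I'+O(\|F\|/R).$$
Applying (3) to $\bar F$ completes the proof. ∎

*Proof of Theorem 5.* Choose $c\in(0,1]$ for which Proposition 8 holds for both $\nu$ and $\lambda$, and for all $I$. Let $t\ne0$, and put $m_k=(c/(4d))^k|t|/d$.

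The largest $t_i$ is at least $m_0$. So one of the $d$ intervals $[m_{k+1},m_k)$, $0\le k<d$, contains no $t_i$. For this $k$, let $I=\{i:t_i\ge m_k\}$. Write $t=t'+t''$ with $t'$ supported on $I$ and $t''$ supported off $I$.

Then $|t''|\le cm_k/4$. By (1), the function $F'=F\circ a_{t''}$ satisfies $\|F'\|\le e^{cm_k/2}\|F\|$. Since $F(\Lambda_t(\theta))=F'(\Lambda_{t'}(\theta))$, Proposition 8 gives
$$\int\varphi\,F(\Lambda_t)\,d\nu=\nu(\varphi)\mu_I(F')+O(e^{-cm_k/2}\|\varphi\|\|F\|),$$
$$\int F(\Lambda_t)\,d\lambda=\mu_I(F')+O(e^{-cm_k/2}\|F\|).$$
As $m_k\gg|t|$, this proves $(*)$. ∎

**Lemma 9.** *For every self-similar measure $\sigma$ on $\mathbb R^d$ there are $\kappa,c>0$ such that $(*)$ holds for $\sigma$ and all $t$ in the cone*
$$\mathcal C_\kappa=\big\{t\in[0,\infty)^d:\ \big|t-\tfrac{|t|}d(1,\dots,1)\big|\le\kappa|t|\big\}.$$

*Proof.* Let $t'=\frac{|t|}d(1,\dots,1)$. Apply Lemma 6 in case (A) to the $e^{-c_1|t|}$-pieces, with $c_1$ small. For some $c_2>0$ this gives
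$$\int\varphi\,F(\Lambda_{t'})\,d\sigma=\sigma(\varphi)m_X(F)+O(e^{-c_2|t|}\|\varphi\|\|F\|),$$
and the same for $\lambda$. Apply both estimates to $F\circ a_{t-t'}$, take $\kappa=c_2/4$, and use (1). ∎

## 4. Transfer of tail events

In this section and in §6 we assume the following.

**(H)** $\nu$ is a compactly supported probability measure on $\mathbb R^d$, $\mathcal C\subset[0,\infty)^d$ is a cone, and $c\in(0,1]$. The estimate $(*)$ holds with exponent $c$ for all $t\in\mathcal C$, both for $\nu$ and for $\lambda$.

By Theorem 5, the condition on $\lambda$ holds whenever $c$ is small enough.

**Lemma 10.** *Assume (H). Let $t^{(n)}\in\mathcal C\setminus\{0\}$ have norms $\tau_n$ satisfying $\tau_{n+1}\ge24(d+1)c^{-1}\tau_n$. Let $Z_n:X\to\mathcal Z_n$ be Borel maps to countable sets. Call $x\in X$ $n$-stable if $Z_n$ is constant on the open ball of radius $\rho_n=e^{-c\tau_n/2}$ about $x$. Suppose that*
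$$\sum_n\lambda\{\theta:\Lambda_{t^{(n)}}(\theta)\text{ is not }n\text{-stable}\}<\infty.\tag{5}$$
*Let $\mathcal E\subset\prod_n\mathcal Z_n$ be measurable and invariant under changes of finitely many coordinates. Then $\{\theta:(Z_n(\Lambda_{t^{(n)}}(\theta)))_n\in\mathcal E\}$ has the same measure for $\nu$ and for $\lambda$.*

*Proof.* Let $U_{n,z}$ be the set of $n$-stable points at which $Z_n=z$. Put
$$F_{n,z}(x)=\big(1-\operatorname{dist}(x,U_{n,z})/\rho_n\big)_+,$$
interpreted as $0$ if $U_{n,z}$ is empty. Then $F_{n,z}\le1_{\{Z_n=z\}}$. So the vector $(F_{n,z}(x))_z\in\ell^1(\mathcal Z_n)$ has at most one non-zero entry, and it is a $2/\rho_n$-Lipschitz function of $x$. Its norm is at most $1$, with equality at stable points.

Let $f_n(\theta)$ be this vector at $x=\Lambda_{t^{(n)}}(\theta)$, and let $\pi_n=\int f_n\,d\lambda$. By (1), $f_n$ is $2e^{3\tau_n}$-Lipschitz.

Let $\mu\in\{\nu,\lambda\}$. Applying $(*)$ to the functions $\sum_z\pm F_{n,z}$ gives
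$$\Big\|\int\varphi\,(f_n-\pi_n)\,d\mu\Big\|_{\ell^1}\ll e^{-c\tau_n/2}\|\varphi\|.\tag{6}$$

Put $s_n=e^{-c\tau_n/(4(d+1))}$. For $k\le n$, the tensor product $g=f_k\otimes\dots\otimes f_{n-1}$ has $\ell^1$ norm at most $1$. Its Lipschitz constant is $O(e^{3\tau_{n-1}})=O(s_n^{-1/2})$. For $k=n$ we read $g=1$.

Take a partition of unity on $\operatorname{supp}\mu$ by $O(s_n^{-d})$ non-negative functions $\varphi$, each with $\|\varphi\|\ll1/s_n$ and support of diameter $O(s_n)$. On each support replace $g$ by one of its values, and use (6). This gives
$$\Big\|\int g\otimes(f_n-\pi_n)\,d\mu\Big\|_{\ell^1}\ll s_n^{1/2}+s_n^{-d-1}e^{-c\tau_n/2}\ll s_n^{1/2}.$$
By telescoping,
$$\Big\|\int f_k\otimes\dots\otimes f_n\,d\mu-\pi_k\otimes\dots\otimes\pi_n\Big\|_{\ell^1}\ll\sum_{j\ge k}s_j^{1/2}=o(1).$$
Here and below, $o(1)$ is as $k\to\infty$, uniformly in $n$.

By (5), $\pi_k\otimes\dots\otimes\pi_n$ has mass $1-o(1)$. The law of $(Z_j(\Lambda_{t^{(j)}}(\theta)))_{k\le j\le n}$ under $\mu$ is a probability vector that dominates $\int f_k\otimes\dots\otimes f_n\,d\mu$ entrywise. It is therefore within $o(1)$ of $\pi_k\otimes\dots\otimes\pi_n$, which does not depend on $\mu$.

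By uniformity in $n$, the laws of the infinite sequence indexed by $j\ge k$ under $\nu$ and under $\lambda$ differ by $o(1)$ in total variation. For every $k$, membership of $\mathcal E$ depends only on these coordinates. Let $k\to\infty$. ∎

## 5. Two lemmas on solid sets

Boxes always have sides parallel to the axes. A set $D$ *cuts* a box if it meets the box without containing it.

**Lemma 11.** *Let $D\subset\mathbb R^n$ be solid.*

1. *If a box in a closed orthant is divided into a grid of $M^n$ congruent boxes, then $D$ cuts at most $nM^{n-1}$ of them.*
2. *Let $0<\delta\le1\le R$. Consider the points $z$ with $|z|\le R$ for which there is $z'$ with $|z'-z|\le\delta$ and exactly one of $z,z'$ in $D$. These points are covered by $O_n((R/\delta)^{n-1})$ cubes of side $\delta$.*

*Proof.* Index the small boxes by $k\in\{1,\dots,M\}^n$, increasing away from the origin. If box $k+(j,\dots,j)$ meets $D$ for some $j\ge1$, then box $k$ lies in $D$. So each diagonal contains at most one cut box, and there are at most $nM^{n-1}$ diagonals.

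For part 2, use the closed cubes of the grid $\delta\mathbb Z^n$. By connectedness, the segment $[z,z']$ meets a cube cut by $D$. Apply part 1 in each orthant. ∎

Fix $(A_q)$ as in Theorem 1 and $\varepsilon>0$. Write
$$v(q)=|A_q|,\qquad\Psi(T)=2+S(T),\qquad E(T)=\Psi(T)^{1/2}(\log\Psi(T))^{2+\varepsilon}.$$
In almost-everywhere statements, implied constants may depend on $\theta$ and on all fixed data. The next lemma adapts Schmidt's argument [S] to solid sets.

**Lemma 12.** *Let $B_q\subset A_q$ be solid Borel sets, possibly empty and not necessarily nested. For $\lambda$-almost every $\theta$,*
$$\#\{(p,q):q\le T,\ q\theta+p\in B_q\}=\sum_{q\le T}|B_q|+O(E(T)).$$

*Proof.* Let $h_q(\theta)\le3^d$ be the number of $p$ with $q\theta+p\in B_q$. Its $\lambda$-mean is $|B_q|$, so the lemma is clear if $S$ is bounded. Assume that it is not.

Let $h_q^*$ count only those $p$ with $\gcd(p_i,q)\le\Psi(q)^2$ for every $i$, and let $\bar h_q=\int h_q^*\,d\lambda$. We use two facts. First, if $a\mid q$, the points $p$ with $a\mid p_i$ contribute $|B_q|/a$ to the mean of $h_q$. Second, since $v$ is non-increasing,
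$$\sum_{q\le T,\ a\mid q}v(q)\le S(T)/a.\tag{7}$$
Together these give
$$\sum_q(|B_q|-\bar h_q)\le d\sum_{a\ge1}\frac1a\sum_{q:\ a\mid q,\ \Psi(q)^2<a}v(q)\le d\sum_{a\ge1}a^{-3/2}<\infty.\tag{8}$$
So it suffices to prove $\sum_{q\le T}(h_q^*-\bar h_q)\ll E(T)$ almost everywhere.

Let $q'\le q$, and put $g=\gcd(q,q')$, $a=q/g$, $L=qq'/g$. The product $h_q^*h_{q'}^*$ counts pairs $(p,p')$, which we divide into two classes.

*Pairs with $p_i/q\ne p_i'/q'$ for every $i$.* Put $K(z)=|q^{-1}B_q\cap(z+q'^{-1}B_{q'})|$. Coordinate slices of solid sets are centred intervals, so $K$ is even in each $z_i$ and non-increasing in each $|z_i|$.

As $p$ runs over representatives modulo $q$ and $p'$ over $\mathbb Z^d$, the difference $p/q-p'/q'$ takes each value in $L^{-1}\mathbb Z^d$ exactly $g^d$ times. Unfolding the integral, the mean number of these pairs is at most
$$g^d\sum_{k\in(\mathbb Z\setminus\{0\})^d}K(k/L)\le(gL)^d\int K=|B_q||B_{q'}|.$$

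*Pairs with $p_i/q=p_i'/q'$ for some $i$.* Here $a\mid p_i$, which forces $a\le\Psi(q)^2$. The mean number of these pairs is at most $3^dd\,v(q)/a$.

Each divisor $a$ of $q$ arises from at most $a$ values $q'\le q$. Put $w(q)=v(q)\,\#\{a\mid q:a\le\Psi(q)^2\}$. For any interval $P$ of integers, the two bounds and (8) give
$$\int\Big(\sum_{q\in P}(h^*_q-\bar h_q)\Big)^2d\lambda\le\Big(\sum_{P}|B_q|\Big)^2-\Big(\sum_P\bar h_q\Big)^2+O\Big(\sum_Pw(q)\Big)\ll\sum_Pw(q).$$

The Gál–Koksma lemma [H, Lemma 1.5] applies to non-negative functions with such a variance bound, provided that $0\le\bar h_q\le w(q)$ and $\mathcal W(T):=\sum_{q\le T}w(q)\to\infty$. It gives, almost everywhere,
$$\sum_{q\le T}(h_q^*-\bar h_q)\ll \mathcal W(T)^{1/2}\log^{3/2+\varepsilon}(\mathcal W(T)+2)+\max_{q\le T}\bar h_q.$$
Finally, $\bar h_q\le2^d$, and (7) gives $\mathcal W(T)\ll\Psi(T)\log\Psi(T)$. ∎

## 6. The critical range

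Assume (H), and fix
$$0<\eta\le\frac{c}{8(d+4)^2}.$$
For $Q=1,2,4,\dots$, call the block $[Q,2Q)$ and its elements *thin* if $v(Q)\le Q^{-1+\eta}$, and *thick* otherwise. A similar division is used in [BHZ2]. A thin integer $q$ satisfies $v(q)\le2q^{-1+\eta}$.

For $l\ge0$, let $N_l=(1+\eta)^l$, and call $[e^{N_l},e^{N_{l+1}})$ the *$l$-th shell*. The shells cover all $q\ge3$. For $k\in\mathbb Z_{\ge0}^d$ put
$$Y_{l,k}=\{y:\ e^{-(k_i+1)\eta N_l}<|y_i|\le e^{-k_i\eta N_l}\text{ for all }i\}.$$
Set $A_q^k=A_q\cap Y_{l,k}$ if $q$ is thin and lies in the $l$-th shell. Set $A_q^k=\emptyset$ if $q$ is thick or $q\le2$.

Only finitely many $k$ matter. Let
$$\mathcal K=\{k\in\mathbb Z^d_{\ge0}:\ |\eta|k|-1|\le(d+3)\eta\}.$$
For thin $q\ge3$ we claim that
$$A_q\setminus\bigcup_{k\in\mathcal K}A_q^k\ \subset\ \{y:|y_1\cdots y_d|\le q^{-1-\eta}\}.\tag{9}$$

To see this, let $y\in A_q$ have no zero coordinate, so that $y\in Y_{l,k}$ for some $k$. By solidity,
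$$e^{-(|k|+d)\eta N_l}<|y_1\cdots y_d|\le2^{-d}v(q)\le e^{-(1-\eta)N_l}.$$
Hence $\eta|k|>1-(d+1)\eta$. If $k\notin\mathcal K$, it follows that $\eta|k|>1+3\eta\ge(1+\eta)^2$. Then $|y_1\cdots y_d|\le e^{-(1+\eta)^2N_l}\le q^{-1-\eta}$, which proves (9).

**Proposition 13.** *Assume (H) and let $k\in\mathcal K\cap\mathcal C$. For $\nu$-almost every $\theta$,*
$$\#\{(p,q):q\le T,\ q\theta+p\in A_q^k\}=\sum_{q\le T}|A_q^k|+O(E(T)).\tag{10}$$

*Proof.* Choose $L\in\mathbb N$ with $(1+\eta)^L\ge24(d+1)/c$. It suffices to prove (10) with $q$ restricted, on both sides, to the shells whose index lies in one residue class modulo $L$. We make this restriction from now on.

The indicator of $Y_{l,k}$ is a signed sum of $2^d$ indicators of solid boxes, with signs independent of $l$. Intersections of solid sets are solid. So Lemma 12 proves (10) for $\lambda$-almost every $\theta$. We transfer this to $\nu$ by Lemma 10, with $t^{(l)}=\eta N_lk\in\mathcal C$.

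*Step 1: the maps $Z_l$.* Write $N=N_l$ and $t=t^{(l)}$. Then
$$\big||t|-N\big|\le(d+3)\eta N\le N/2.$$
Divide the thin part of the $l$-th shell into $O(e^{2\eta N}+N)$ half-open intervals $P$ of length at most $e^{(1-\eta)N}$. By thinness,
$$\sum_{q\in P}v(q)\ll1.\tag{11}$$

The set $D=\{(y,x)\in\mathbb R^d\times\mathbb R:\ y\in A_{\max(1,\lceil|x|\rceil)}\}$ is solid. Put
$$\Omega_P=a_t\big(D\cap(Y_{l,k}\times P)\big),\qquad Z_l(\Lambda)=\big(\#(\Lambda\cap\Omega_P)\big)_P.$$
The $P$-th entry of $Z_l(\Lambda_t(\theta))$ is exactly the number of $(p,q)$ with $q\in P$ and $q\theta+p\in A_q^k$.

*Step 2: stability.* Let $R=e^{(d+4)\eta N}$. Points $z\in\Omega_P$ satisfy $|z_i|\le1$ for $1\le i\le d$, and $1/R\le z_0\le R$.

Suppose that $\Lambda$ is not stable for $Z_l$. Then there are $P$, a vector $z\in\Lambda$, and a matrix $g$ within $e^{-c|t|/2}\le e^{-cN/4}$ of the identity, such that exactly one of $z,gz$ lies in $\Omega_P$. It follows that $|z|\ll R$ and
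$$|gz-z|\le\delta:=CRe^{-cN/4}$$
for a constant $C=C(d)\ge1$. For large $l$ we have $e^{-|t|}\le\delta<1/R$. So both $z$ and $gz$ lie in the half-space $\{z_0>0\}$.

Within this half-space, $\Omega_P$ is a Boolean combination of $O(1)$ solid sets, namely $a_tD$ and centred coordinate slabs. One of these contains exactly one of $z,gz$. By Lemma 11(2), $z$ lies in a union of $O((R/\delta)^d)$ cubes of side $\delta$, and this union depends only on $l$ and $P$.

The $\lambda$-mean number of points of $\Lambda_t(\theta)$ with $z_0>0$ in one such cube is at most
$$(\delta e^{|t|}+1)\,\delta^de^{-|t|}\le2\delta^{d+1}.$$
Summing over the cubes and over $P$,
$$\lambda\{\theta:\Lambda_t(\theta)\text{ is not stable}\}\ll(e^{2\eta N}+N)R^{d+1}e^{-cN/4}\ll e^{-cN/8}.$$
This verifies (5).

*Step 3: the tail event.* Let $T_P$ be the largest integer smaller than the right endpoint of $P$. At $T=T_P$, the left side of (10) is a sum of entries of the vectors $Z_l(\Lambda_{t^{(l)}}(\theta))$.

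The assertion that (10) holds at all the points $T_P$, with some implied constant, is therefore a measurable condition on this sequence of vectors. Since $E\gg1$, it is unaffected by changing finitely many of them. It holds $\lambda$-almost everywhere, so by Lemma 10 it holds $\nu$-almost everywhere.

By (11), both $\Psi$ and the main term change by $O(1)$ across each $P$. The count is monotone in $T$, and neither the count nor the main term changes outside the intervals $P$. Hence (10) holds for all $T$. ∎

## 7. Discrepancy

Thick blocks are handled by a discrepancy bound. The proof of (i) below follows Kleinbock–Margulis [KM], and the deduction of (ii) from (i) is classical (see [KN]). Put $r(h)=\prod_i\max(1,|h_i|)$.

**Lemma 14.** *Let $\nu$ be a self-similar product. For $\nu$-almost every $\theta$, the following hold for every $\gamma\in(0,1]$.*

*(i) $\langle h\cdot\theta\rangle\gg r(h)^{-1-\gamma}$ for all $h\in\mathbb Z^d\setminus\{0\}$.*

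*(ii) Uniformly over $Q\in\mathbb N$, intervals of integers $P\subset[1,2Q]$, and boxes $B$ with sides at most $1/2$,*
$$\#\{(p,q):q\in P,\ q\theta+p\in B\}=|B|\,\#P+O(Q^\gamma).$$

*(iii) $\prod_i\langle q\theta_i\rangle>q^{-1-\gamma}$ for all large $q$.*

*Proof.* (i) Let $\ell(\Lambda)$ be the length of a shortest non-zero vector of $\Lambda$. Let $t\in[0,\infty)^d$ and $0<s<1/2$. Non-zero vectors of $\Lambda_t(\theta)$ with $q=0$ have length at least $1$. Summing over $1\le q\le2se^{|t|}$ therefore gives $\lambda\{\ell(\Lambda_t(\theta))\le2s\}\ll s^{d+1}$.

Since $\log\ell$ is Lipschitz, there is $F$ with $1_{\{\ell\le s\}}\le F\le1_{\{\ell\le2s\}}$ and $\|F\|\ll1$. Theorem 5 gives
$$\nu\{\ell(\Lambda_t(\theta))\le s\}\ll s^{d+1}+e^{-c|t|}.$$
Apply the Borel–Cantelli lemma over $t\in\mathbb Z_{\ge0}^d$, and round real $t$ to integers. For almost every $\theta$ and every $\gamma'>0$, we obtain $\ell(\Lambda_t(\theta))\gg e^{-\gamma'|t|}$ for all $t\in[0,\infty)^d$.

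The same holds for the dual lattices. Indeed, $\ell(\Lambda)^d\ll\ell(\Lambda^*)$, by Minkowski's theorem in the hyperplane orthogonal to a shortest dual vector. The dual of $\Lambda_t(\theta)$ consists of the vectors
$$\big(e^{-t_1}h_1,\dots,e^{-t_d}h_d,\ e^{|t|}(n-h\cdot\theta)\big),\qquad(h,n)\in\mathbb Z^{d+1}.$$
Given $h\neq0$, take $t_i=\log\max(1,|h_i|)+b$ with $b=\frac\gamma{d+1}\log r(h)$. For small enough $\gamma'$ we get
$$\max\big(e^{-b},\ r(h)e^{db}\langle h\cdot\theta\rangle\big)\gg e^{-b/2}.$$
This proves (i) when $r(h)$ is large. Applied to multiples of $h$, it also shows that $\langle h\cdot\theta\rangle$ never vanishes. This covers the remaining finitely many $h$.

(ii) By the Erdős–Turán–Koksma inequality [KN, Chapter 2], the error is
$$\ll1+\sum_{0<\max|h_i|\le Q}\frac1{r(h)\langle h\cdot\theta\rangle}.$$
Divide the sum into $O(\log^d2Q)$ dyadic ranges $\max(1,|h_i|)\in[H_i,2H_i)$, and put $H=\prod H_i\le Q^d$. By (i), the $O(H)$ points $h\cdot\theta \bmod 1$ from one range are at distance $\gg H^{-1-\gamma}$ from each other and from $0$. So that range contributes $O(H^\gamma\log2H)$. Since (i) holds for every $\gamma$, (ii) follows.

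(iii) Suppose that $\prod_i\langle q\theta_i\rangle\le q^{-1-\gamma}$, and let $J=\lfloor q^{\gamma/(d+1)}\rfloor$. The $J$ points $jq\theta$, $1\le j\le J$, lie modulo $1$ in the box $\{|y_i|\le\min(\frac12,J\langle q\theta_i\rangle)\}$. This box has volume $O(1/(Jq))$. Applying (ii) to its $2^d$ orthant parts, with $P=[1,Jq]$, gives $J\ll q^{\gamma'}$ for every $\gamma'>0$. So $q$ is bounded. ∎

## 8. Proof of Theorem 1 and the corollaries

By Theorem 5, (H) holds with $\mathcal C=[0,\infty)^d$. Fix $\eta$ as in §6 and put $\eta_0=\eta/2$. It suffices to treat a fixed $\varepsilon$. Let $\theta$ satisfy Lemma 14, and also Proposition 13 for every $k\in\mathcal K$.

**Thin blocks.** By (9) and Lemma 14(iii), only finitely many solutions with $q$ thin lie outside the disjoint sets $A_q^k$, $k\in\mathcal K$. The volumes of the sets on the left of (9) are $O(q^{-1-\eta}\log^{d-1}q)$, which is summable. Summing (10) over $\mathcal K$, the number of solutions with thin $q\le T$ is
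$$\sum_{q\le T,\ q\text{ thin}}v(q)+O(E(T)).\tag{12}$$

**Thick blocks.** Let $[Q,2Q)$ be thick, and put $V=Qv(Q)>Q^\eta$. Let $\beta=1/2$ if every $A_q$ is a box, and $\beta=d/(d+1)$ otherwise. We claim that, for every $\gamma>0$ and every interval of integers $P\subset[Q,2Q)$,
$$\#\{(p,q):q\in P,\ q\theta+p\in A_q\}=\sum_{q\in P}v(q)+O(Q^{2\gamma}V^\beta).\tag{13}$$

By Lemma 14(i), $q\theta+p$ has no zero coordinate. We treat the positive orthant; the others are identical.

Divide $(0,1]$ into $(0,\frac1{2Q}]$ and the intervals $(2^{-j-1},2^{-j}]$, $0\le j\le\log_2Q$. Taking products divides $(0,1]^d$ into $O(\log^d2Q)$ cells. A cell with a side $(0,\frac1{2Q}]$ contributes $O(Q^\gamma)$ to the count, by Lemma 14(ii), and $O(1)$ to the main term. A cell disjoint from $A_Q$ contributes nothing.

Any other cell $B$ has $|B|\le v(Q)$, by solidity. Divide it into a grid of $M^d$ congruent boxes. Let $B_q^-$ be the union of those contained in $A_q$, and $B_q^+$ the union of those meeting $A_q$. By Lemma 11(1),
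$$B_q^-\subset A_q\cap B\subset B_q^+,\qquad\sum_{q\in P}|B_q^+\setminus B_q^-|\le dV/M.$$

The sets $B_q^\pm$ decrease with $q$. Hence $\{(q,y):q\in P,\ y\in B_q^\pm\}$ is a disjoint union of at most $M^d$ products of an interval and a box. If every $A_q$ is a box, then $B_q^\pm$ is a box or is empty, and it changes $O(M)$ times as $q$ increases. In that case $O(M)$ products suffice.

By Lemma 14(ii), the error from the cell $B$ is $O(V/M+M^dQ^\gamma)$ in general, and $O(V/M+MQ^\gamma)$ for boxes. Taking $M=\lceil V^{1-\beta}\rceil$ and summing over the cells proves (13).

**Conclusion.** A thick block with $Q\le T$ satisfies
$$Q^\eta<V\le S(Q)\le S(T).$$
So there are $O(\log\Psi(T))$ such blocks. For small $\gamma$, their errors in (13) total $O(\Psi(T)^{\beta+\varepsilon})$. Together with (12), this gives the first two bounds of Theorem 1.

If $S$ is bounded, or if $v(q)\ll q^{-1+\eta_0}$, there are only finitely many thick blocks. Then (12) gives $\mathcal N(\theta,T)=S(T)+O(E(T))$. This proves the remaining assertions. ∎

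Corollary 2 is the case $A_q=\prod_i[-\psi_i(q),\psi_i(q)]$.

For Corollary 3, take $A_q=\{y\in[-1,1]^d:|y_1\cdots y_d|<\psi(q)\}$. For $0<\psi(q)\le1/2$ we have $|A_q|\asymp\psi(q)\log^{d-1}(1/\psi(q))$. It remains to check that $\sum|A_q|$ and $\sum\psi(q)\log^{d-1}q$ converge together. If either converges, monotonicity gives $\psi(q)\le1/q$ for large $q$. The terms with $\psi(q)<q^{-2}$ are summable in both series, and the remaining terms are comparable. ∎

## 9. Proof of Theorem 4

By Lemma 9, (H) holds for $\sigma$ with $\mathcal C=\mathcal C_\kappa$. Choose $\eta$ as in §6, and so small that every $k\in\mathbb Z_{\ge0}^d$ with $\max_i|\eta k_i-1/d|\le(d+3)\eta$ lies in $\mathcal C$.

We may replace $\psi(q)$ by $\min(\psi(q),1/q)$. The series still diverges: if $\psi(q)\ge1/q$ for infinitely many $q$, then by monotonicity each corresponding range $[q/2,q]$ contributes $\gg1$.

Let $A_q=\{y\in[-1,1]^d:|y_1\cdots y_d|<\psi(q)\}$. As in §8, $S(T)\to\infty$. Since $v(q)\ll q^{-1}\log^{d-1}(2q)$, all large $q$ are thin. The integers with $\psi(q)<2q^{-1-\eta}$ contribute $O(1)$ to $S(T)$.

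Let $q$ be any other large integer, lying in the $l$-th shell, and write $N=N_l$. Consider the set $\Theta_q$ of $y\in(0,\infty)^d$ with
$$e^{-N/d-\eta N}<y_i\le e^{-N/d}\quad(i<d),\qquad \psi(q)/2<y_1\cdots y_d<\psi(q).$$
Its volume is $\frac12\psi(q)(\eta N)^{d-1}\gg v(q)$.

On $\Theta_q$ we have $e^{-(1+3\eta)N}\le q^{-1-\eta}<y_1\cdots y_d\le e^{-N}$, and therefore
$$e^{-N/d-3\eta N}\le y_d\le e^{-N/d+(d-1)\eta N}\le1.$$
By (9) and the choice of $\eta$, it follows that $\Theta_q\subset\bigcup_{k\in\mathcal K\cap\mathcal C}A_q^k$. Hence, for large $T$,
$$\sum_{k\in\mathcal K\cap\mathcal C}\ \sum_{q\le T}|A_q^k|\gg S(T).$$

Since $E(T)=o(S(T))$, Proposition 13 shows that $\mathcal N(\theta,T)\to\infty$ for $\sigma$-almost every $\theta$. Each $q$ accounts for at most $3^d$ solutions, and each solution gives $\prod_i\langle q\theta_i\rangle<\psi(q)$. ∎

## References

[AG] G. Aggarwal, A. Gorodnik, *Cone upgrade for effective equidistribution and weighted Khintchine–Schmidt theorem on fractals*, arXiv:2609.04953.

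[BHZ1] T. Bénard, W. He, H. Zhang, *Khintchine dichotomy for self-similar measures*, J. Amer. Math. Soc. 39 (2026), 587–623.

[BHZ2] T. Bénard, W. He, H. Zhang, *Khintchine dichotomy and Schmidt estimates for self-similar measures on $\mathbb R^d$*, arXiv:2508.09076.

[CY] S. Chow, H. Yu, *Simultaneous and multiplicative Diophantine approximation on missing-digit fractals*, arXiv:2412.12070.

[FL] D.-J. Feng, K.-S. Lau, *Multifractal formalism for self-similar measures with weak separation condition*, J. Math. Pures Appl. 92 (2009).

[G] P. Gallagher, *Metric simultaneous Diophantine approximation*, J. London Math. Soc. 37 (1962).

[H] G. Harman, *Metric Number Theory*, Oxford University Press, 1998.

[KL] O. Khalil, M. Luethi, *Random walks, spectral gaps, and Khintchine's theorem on fractals*, Invent. Math. 232 (2023).

[KLW] D. Kleinbock, E. Lindenstrauss, B. Weiss, *On fractal measures and Diophantine approximation*, Selecta Math. 10 (2004).

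[KM] D. Kleinbock, G. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).

[KN] L. Kuipers, H. Niederreiter, *Uniform Distribution of Sequences*, Wiley, 1974.

[S] W. M. Schmidt, *A metrical theorem in Diophantine approximation*, Canad. J. Math. 12 (1960).

[Sh] L. Shao, *Khintchine dichotomy for images of self-similar measures and almost random walks*, arXiv:2610.13099.

[St] A. Strömbergsson, *An effective Ratner equidistribution result for $\mathrm{SL}(2,\mathbb R)\ltimes\mathbb R^2$*, Duke Math. J. 164 (2015).

[Z] H. Zhang, *On effective equidistribution for product-type self-affine measures*, arXiv:2610.22001.
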